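# Undirected polymers on the hypercube: the limit law of the ground state and the law of the optimal path

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law and the extremal process of unoriented first-passage percolation on the $n$-cube, between any two vertices at macroscopic distance. The optimal path has Gaussian fluctuations, asymptotically independent of its weight. For antipodal endpoints we identify its whole law up to $o(1)$ in total variation. We also find the limits of the covering time and of the weighted diameter.

## 1. Introduction

Give the edges of $\{0,1\}^n$ i.i.d. positive weights. Vertices are added modulo 2, and $|x|$ is the number of ones in $x$. A *path* is self-avoiding and may cross edges in either direction. Write $|\pi|$ for its number of edges, $X(\pi)$ for its weight, and $T(u,v)$ for the least weight of a path from $u$ to $v$. Define a continuous function $\vartheta$ on $[0,1]$ by $\vartheta(0)=0$ and
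$$(\sinh\vartheta(\alpha))^{\alpha}(\cosh\vartheta(\alpha))^{1-\alpha}=1 .$$
Put $\mathsf E=\vartheta(1)=\log(1+\sqrt2)$.

### Previous results

The following is known for standard exponential weights.

* Fill and Pemantle [FP], using an argument of Durrett, showed that $T(\mathbf 0,\mathbf 1)\ge \mathsf E-o(1)$ with high probability.
* Martinsson [M1] proved $\|T(\mathbf 0,\mathbf 1)-\mathsf E\|_q=\Theta(1/n)$ for $1\le q<\infty$. He also showed that a property holding with probability $1-o(1)$ for a certain random walk bridge does so for the optimal path. In [M2, §1.2] he proved that, for every sequence $z_n$,
$$T(\mathbf 0,z_n)-\vartheta(|z_n|/n)\to0\quad\text{in probability.}\tag{1.1}$$
* The main theorem of Kistler and Schertzer [KS] gives, for fixed $\varepsilon>0$, a path of weight at most $\mathsf E+\varepsilon$ with a prescribed coarse-grained geometry. They leave fluctuations and weak limits open, and suggest a central limit theorem for the optimal length.
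* The covering time $\max_vT(\mathbf 0,v)$ lies asymptotically between $1.414\ldots$ [FP] and $\mathsf E+\log2=1.574\ldots$. The diameter is asymptotically at most $\mathsf E+2\log 2$. Both upper bounds combine Bollobás–Kohayakawa [BK] with [M1].

A limit law is known for the *oriented* cube, by Kistler, Schertzer and Schmidt [KSS]. The recent limit theorems of Dey and Kim [DK] assume a uniform spectral gap, which the cube lacks. To my knowledge, no limit law was known for the unoriented cube.

### Setting

Assume that the weights have a bounded density $p$ with
$$p(w)=1+\beta w+o(w)\qquad(w\downarrow0).$$
Exponential weights have $\beta=-1$, and uniform weights have $\beta=0$. Let $z=z_n$ satisfy $\alpha_n=|z|/n\to\alpha\in(0,1]$, and let $\Gamma_n$ be the optimal path from $\mathbf 0$ to $z$. Put
$$\theta=\vartheta(\alpha),\qquad \lambda=\alpha\coth\theta+(1-\alpha)\tanh\theta,\qquad \kappa=\theta/\lambda,\qquad c_*=e^{\beta\theta-\kappa}.$$
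Define $\theta_n,\lambda_n$ in the same way from $\alpha_n$.

**The random shift.** Let $(\eta_i)$ be a rate-one Poisson process on $(0,\infty)$. Give its points independent marks $\chi_i$, equal to $\coth\theta$ with probability $\alpha$ and to $\tanh\theta$ otherwise. Build a tree in which every vertex, independently, has child edges carrying the factors $\chi_ie^{-\lambda\eta_i}$. Let $W_k$ be the sum, over generation $k$, of the products of the factors along ancestral lines. This is a martingale of mean one. Its limit $W$ is almost surely positive (Lemma 2). Let $W'$ be an independent copy.

**The bridge.** A *timed walk* $\gamma$ from $\mathbf 0$ consists of directions $d_1,\dots,d_l\in\{1,\dots,n\}$ and jump times $0=s_0<s_1<\dots<s_l$. Its *duration* is $s_l$, and $\gamma(t)$ is its position at time $t$. We regard a weighted path as a timed walk by letting $s_j$ be the weight of its first $j$ edges.

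Let $\nu$ be counting measure on direction sequences times Lebesgue measure on jump times. Let $M_l(y)$ count the walks of length $l$ from $\mathbf 0$ to $y$. The timed walks that end at $y$ and have duration at most $t$ have $\nu$-mass
$$m_t(y)=\sum_l M_l(y)\frac{t^l}{l!}=(\sinh t)^{|y|}(\cosh t)^{n-|y|}.$$
Let $Q_{y,t}$ be the normalized restriction of $\nu$ to these walks. Under $Q_{y,t}$ the coordinates are independent, and coordinate $i$ flips at the points of a rate-one Poisson process on $[0,t]$ conditioned to have parity $y_i$. Put $Q_n=Q_{z,\theta_n}$.

Two timed walks are *$K$-close* if, after deleting at most $K$ jumps from each, their direction sequences agree and corresponding times differ by at most $K/n$. A sequence $Y_n$ of $\mathbb R^q$-valued functions of timed walks is *stable* if, for every $K$,
$$\sup\{|Y_n(\gamma')-Y_n(\gamma)|:\gamma'\text{ is $K$-close to }\gamma\}\to0\quad\text{in $Q_n$-probability.}$$

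### New results

**Theorem A.** *Let $Y_n$ be stable, and suppose that its law under $Q_n$ converges to $\mu$. Then*
$$\sum_{\pi:\mathbf 0\to z}\delta_{(n(X(\pi)-\theta_n),\,Y_n(\pi))}$$
*converges in law to the Cox process directed by $c_*WW'\,\lambda e^{\lambda\xi}d\xi\otimes\mu$. The convergence is that of finite measures on $(-\infty,b]\times\mathbb R^q$, for every $b$. In particular,*
$$\mathbb P\big(n(T(\mathbf 0,z)-\theta_n)>\xi\big)\to\mathbb E\exp\big(-c_*WW'e^{\lambda\xi}\big).$$
*Moreover, $Y_n(\Gamma_n)$ converges in law to $\mu$ and is asymptotically independent of $n(T(\mathbf 0,z)-\theta_n)$.*

In the setting of [KS], that is, for $z=\mathbf 1$ and exponential weights, $\lambda=\sqrt2$ and $c_*=(1+\sqrt2)^{-1-1/\sqrt2}$. Here $\mathbb EW_{k+1}^2=1+\mathbb EW_k^2/\sqrt2$, so $\mathbb EW^2=2+\sqrt2$. Thus $W$ is not exponential, unlike its oriented counterpart.

**Theorem B.** *Let $z=\mathbf 1$, and let $S_n$ be the probability measure on paths from $\mathbf 0$ to $\mathbf 1$ with $S_n(\pi)\propto \mathsf E^{|\pi|}/|\pi|!$. Then*
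$$\sum_\pi\big|\mathbb P(\Gamma_n=\pi)-S_n(\pi)\big|\to0 .$$

**Corollary.**

1. *$(|\Gamma_n|-\lambda_n\theta_nn)/\sqrt n$ converges to a centered normal law with variance*
$$\lambda\theta+\theta^2\Big(\frac{1-\alpha}{\cosh^2\theta}-\frac{\alpha}{\sinh^2\theta}\Big).$$
*For $z=\mathbf 1$ this variance is $\sqrt2\,\mathsf E-\mathsf E^2$.*
2. *Let $z=\mathbf 1$, $0\le s<s+t\le\mathsf E$ and $D=\sinh t\,\cosh(\mathsf E-t)$. Then $(|\Gamma_n(s)+\Gamma_n(s+t)|-nD)/\sqrt n$ converges to $N(0,D(1-D))$.*
3. *For exponential weights, $n^2\operatorname{Var}T(\mathbf 0,\mathbf 1)\to\pi^2/12+\operatorname{Var}(\log W)$.*

The function $D$ is the distance profile of [KS]. That paper constructs near-optimal paths in an auxiliary class modelled on this profile. The results above describe the minimizer itself.

**Theorem C.** *Let the weights be standard exponentials. Put $H(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$ and $\theta^*=\max_{[0,1]}(\vartheta+H)\approx1.435$. Then, in probability,*
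$$\max_vT(\mathbf 0,v)\to\theta^*,\qquad \max_{u,v}T(u,v)\to\theta^*+\log2 .$$

**Method.** As in [KSS], we condition on the edges near the two endpoints and use a Poisson approximation. The usual error bound requires counting overlapping pairs of paths, which is very hard without orientation. We avoid it by showing that an overlap forces a single cheap bypass of one path. A first moment under the bridge then excludes such bypasses. The use of the bridge, and of competitors to a given path, is inspired by [M1, M2]. Theorems A and B use no earlier result on this model.

## 2. Estimates for the bridge

Throughout, $n$ is large and $c,C$ are positive constants independent of $n$. A sequence $(y,\tau)$ is *admissible* if $|y+z|=O(1)$ and $\tau=\theta_n+O(1/n)$. In this section $Q=Q_{y,\tau}$ for an admissible sequence, $Q[\cdot]$ denotes expectation, and $h=\tau-t$. Note that $\tau<1$.

Let $r_t(x)=\partial_t\log m_t(x)=|x|\coth t+(n-|x|)\tanh t$. Then
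$$|x|\le r_t(x)\le |x|/t+nt,\qquad m_t(x)\le t^{|x|}e^{nt^2/2}.\tag{2.1}$$
Since $m_{\theta_n}(z)=1$,
$$m_\tau(y)=(1+o(1))(\coth\theta)^{|z|-|y|}e^{\lambda n(\tau-\theta_n)}.\tag{2.2}$$
The bridge is a Markov process with
$$Q(\gamma(s)=x,\ \gamma(s+t)=x')=\frac{m_s(x)\,m_t(x+x')\,m_{\tau-s-t}(x'+y)}{m_\tau(y)}.\tag{2.3}$$
Hence $\gamma(s)+\gamma(s+t)$ has the law of $\gamma(t)$. The coordinates of $\gamma(t)$ are independent Bernoulli variables with means
$$\frac{\sinh t\cosh h}{\sinh\tau}\quad(y_i=1),\qquad \frac{\sinh t\sinh h}{\cosh\tau}\quad(y_i=0).\tag{2.4}$$
Each differs from $y_i$ with probability at most $Ch$.

The length $l\ge|y|$ is a sum of $n$ independent counts. It has mean $\tau r_\tau(y)=\lambda_n\theta_nn+O(1)$ and variance $O(n)$. Given the directions, the jump times are uniform order statistics. They cut $[0,\tau]$ into gaps $g_0,\dots,g_l$, and
$$U:=\frac n2\sum_jg_j^2\to\kappa\quad\text{in }L^1(Q).\tag{2.5}$$
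Indeed, writing the gaps as normalized exponentials gives convergence in probability. The means converge because $Q[U\mid l]=n\tau^2/(l+2)$ is bounded and tends to $\kappa$ in probability.

The weights on a fixed path have density $\mathsf p(\gamma)=\prod_jp(s_j-s_{j-1})$. We have $p(w)\le e^{Cw}$, and the largest gap tends to zero by (2.5). Therefore
$$\mathsf p(\gamma)\le e^{Cs_l},\qquad \mathsf p(\gamma)\to e^{\beta\theta}\quad\text{in $Q$-probability.}\tag{2.6}$$

**Lemma 1.** *For every $\delta\in(0,\theta)$ there are $\varepsilon\in(0,1)$ and $c,C$ such that*
$$Q[m_t(\gamma(t))^\varepsilon]\le Ce^{-cnh}\qquad(\delta\le t\le\tau).$$

*Proof.* Let $F(t)=Q[\log m_t(\gamma(t))]$, a version of the function in Martinsson's criterion [M2]. It is continuous, with $F(0)=0$ and $F(\tau)=O(1)$. By (2.3), the conditional Shannon entropy satisfies
$$\operatorname{Ent}(\gamma(s)\mid\gamma(s+t))=F(s+t)-F(s)-F(t).$$
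The left side is nondecreasing in $t$, by the Markov property and the data processing inequality. So $F$ is convex.

At time $\tau/2$ the coordinates with $y_i=1$ are fair bits. Thus $F(\tau)-2F(\tau/2)\ge|y|\log2$, and convexity gives
$$F(t)\le \frac t\tau F(\tau)-\frac{|y|\log2}{\tau}\min(t,h).\tag{2.7}$$
For $t\ge\delta$ it follows that $F(t)\le C-cnh$.

Also, $\log m_t(\gamma(t))-F(t)=\big(|\gamma(t)|-Q[|\gamma(t)|]\big)\log\tanh t$. For $t\ge\delta$ this is a sum of independent, centered, uniformly bounded variables, with total variance at most $Cnh$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we obtain for small $\varepsilon$
$$Q[m_t(\gamma(t))^\varepsilon]\le\exp(C-c\varepsilon nh+C\varepsilon^2nh).$$
Choose $\varepsilon$ small enough. ∎

**Lemma 2.** *$\mathbb EW=1$, and $W>0$ almost surely.*

*Proof.* Take $(y,\tau)=(z,\theta_n)$, so that $F(\tau)=0$. Then (2.7) gives $F'(\theta_n)\ge|z|\log 2/\theta_n$. Differentiating $F(t)=Q[|\gamma(t)|]\log\tanh t+n\log\cosh t$ with the help of (2.4) gives
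$$F'(\theta_n)/n\to\lambda+\big(\alpha\coth\theta-(1-\alpha)\tanh\theta\big)\log\tanh\theta=\lambda-\mathbb E[\chi\log\chi].$$
This limit is therefore positive.

Let $\rho(q)=\mathbb E\sum_i(\chi_ie^{-\lambda\eta_i})^q=\mathbb E[\chi^q]/(q\lambda)$. We have $\rho(1)=1$, and we have just shown that $\rho'(1)<0$, which is Biggins' condition [B]. Choose $q\in(1,2]$ with $\rho(q)<1$. Since $\mathbb EW_1^2<\infty$, the von Bahr–Esseen inequality, applied conditionally on the first $k$ generations, gives
$$\mathbb E|W_{k+1}-W_k|^q\le2\rho(q)^k\,\mathbb E|W_1-1|^q.$$
So $W_k\to W$ in $L^q$, and $\mathbb EW=1$. Finally, $W=0$ forces infinitely many independent copies of $W$ to vanish. This has probability zero. ∎

### Pieces of the bridge

For $0\le i<j\le l$, the *piece* of $\gamma$ between its $i$th and $j$th vertices is again a timed walk $\sigma$, after translation in space and time. We write $a=j-i$ for its length, $x$ for its displacement and $t=s_j-s_i$ for its duration. For $f\ge0$,
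$$Q\Big[\sum_{\text{pieces}}f(\sigma)\Big]=\int_{0<t<\tau}f(\sigma)\,\frac{m_h(x+y)}{m_\tau(y)}\big(1+hr_h(x+y)\big)\,\nu(d\sigma).\tag{2.8}$$
To see this, cut the piece out. What remains is a timed walk to $x+y$ of duration at most $h$. If it has $l'$ steps, the piece can be reinserted in $l'+1$ places, and the mean of $l'$ under $Q_{x+y,h}$ is $hr_h(x+y)$. These operations only rearrange the increments $s_j-s_{j-1}$, so they preserve Lebesgue measure.

If $f$ depends only on $(x,t)$, then (2.8) equals
$$\int_0^\tau Q\Big[f(\gamma(t),t)\,r_t(\gamma(t))\,\big(1+hr_h(\gamma(t)+y)\big)\Big]dt.\tag{2.9}$$

Put $c_0=\alpha/2$ and $L=\coth(\theta/2)$. Fix $\delta\in(0,\theta/3]$ with $(L+1)^2\delta\le c_0/2$. By (2.1),
$$m_h(x+y)/m_\tau(y)\le L^{|x|}e^{-c_0nt}\qquad(t\le\delta).\tag{2.10}$$
For $A\ge0$ define
$$\Phi_A(\sigma)=\sum_{a'\ge0:\ a+a'\ge4}M_{a'}(x)\frac{(t+A/n)^{a'}}{a'!}\ \le\ m_{t+A/n}(x).$$

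**Lemma 3.** *For fixed $A\ge 0$ and all $R\ge0$,*
$$Q\Big[\sum_{\text{pieces}:\ t\le\delta}\Phi_A(\sigma)\Big]\le \frac{C_A}n,\qquad Q\Big[\sum_{\text{pieces}:\ t>\delta,\ h\ge R/n}\min(1,\Phi_A(\sigma))\Big]\le C_Ae^{-cR}.$$

*Proof.* We have $\sum_xM_a(x)M_{a'}(x)=M_{a+a'}(\mathbf 0)$. The steps of a closed walk can be paired so that paired steps have equal directions. Hence closed walks have even length, and $M_{2j}(\mathbf 0)\le(2j-1)!!\,n^j$. With $v=(L+1)t+A/n$, the binomial theorem gives
$$\sum_{\substack{a\ge1,\ a'\ge 0\\ a+a'\ge4}}M_{a+a'}(\mathbf 0)\,\frac{L^at^{a-1}}{(a-1)!}\frac{(t+A/n)^{a'}}{a'!}
=L\sum_{j\ge2}M_{2j}(\mathbf 0)\frac{v^{2j-1}}{(2j-1)!}\le Ln^2v^3e^{nv^2/2}.$$
Now use (2.8), (2.10), $|x|\le a$ and $1+hr_h\le Cn$. By the choice of $\delta$, the first expectation is at most
$$C_An^3\int_0^\delta v^3e^{-c_0nt/2}dt\le C_A/n.$$

For $t>\delta$ we have $r_t\le Cn$. Hence $\min(1,\Phi_A)\le C_Am_t(x)^{\varepsilon/2}$, with $\varepsilon$ from Lemma 1. By (2.1) and (2.4), the $L^2(Q)$ norm of $1+hr_h(\gamma(t)+y)$ is at most $C(1+nh)$. So (2.9), Cauchy–Schwarz and Lemma 1 bound the second expectation by
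$$C_A\int_{R/n}^\infty n(1+nh)e^{-cnh}dh.$$
This gives the claim after decreasing $c$. ∎

**Lemma 4.** *(a) The $Q$-probability that there is a closed piece of length at least four is $O(1/n)$.*

*(b) For fixed $j\ge1$, the bridge visits a given vertex $x$ with $|x|=j$ with probability $O(n^{-j})$.*

*Proof.* By (2.4), $Q(\gamma(t)=x)\le e^{-cn}$ when $t\ge\delta$ and $|x|=O(1)$.

A closed piece of length at least four has $\Phi_0\ge1$, from the term $a'=0$. So (a) follows from Lemma 3 for $t\le\delta$, and from (2.9) for $t>\delta$.

The mean number of visits to $x$ is $\int_0^\tau r_t(x)Q(\gamma(t)=x)\,dt$. By (2.1) and (2.10), it is at most
$$C\int_0^\delta(j/t+nt)\,t^je^{-c_0nt/2}dt+Cne^{-cn}=O(n^{-j}).\qquad∎$$

## 3. The conditional intensity

Fix $k\ge0$. Let $V_0$ and $V_z$ be the Hamming balls of radius $k$ about $\mathbf 0$ and $z$. Let $\mathcal F_k$ be generated by the weights of the edges lying inside either ball.

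A walk from $\mathbf 0$ to $z$ is *regular* if it is self-avoiding, its vertices in $V_0$ are exactly its first $k+1$, and its vertices in $V_z$ are exactly its last $k+1$. For $k=0$ this just means self-avoiding. The edges of a regular path other than the first $k$ and last $k$ are its *middle edges*. Their weights are independent of $\mathcal F_k$.

A *head* is a $k$-step path from $\mathbf 0$ with distinct directions, and a *tail* is such a path into $z$. An *end pair* $\mathbf e$ consists of a head and a tail. It is *generic* if all $2k$ directions are distinct. Write $X(\mathbf e)$ for its total weight, and $y_{\mathbf e}$ for the displacement from the end of the head to the start of the tail. For a timed walk $\gamma$ to $y_{\mathbf e}$, let $\hat\gamma$ be the concatenation of the weighted head, $\gamma$, and the weighted tail.

Say that a sequence $G_n$ of $[0,1]$-valued functions of timed walks *has value $g$* if
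$$Q_{y_{\mathbf e},\tau}\big[\mathbf 1\{\hat\gamma\text{ regular}\}\,G_n(\hat\gamma)\big]\to e^{-\kappa}g\tag{3.1}$$
for every $k\ge0$, every $\tau=\theta_n+O(1/n)$, and every sequence of generic weighted end pairs with $X(\mathbf e)=O(1/n)$. Since all such sequences are allowed, the convergence is uniform once the $O(\cdot)$ constants are fixed.

**Lemma 5.** *If $G_n$ is stable and $Q_n[G_n]\to g$, then $G_n$ has value $g$.*

*Proof.* Write $Q=Q_{y_{\mathbf e},\tau}$ and $\tilde G(\gamma)=G_n(\hat\gamma)$. Let $N=\#\{j:d_j=d_{j+1}\}$ count the immediate reversals of $\gamma$.

*Step 1: regularity is asymptotically the event $N=0$.* Let $u$ be the end of the head, so that $|u|=k$. A vertex of $V_0$ at distance $j$ from $u$ differs from $u$ in at most $j/2$ coordinates outside the support of $u$. There are $O(n^{\lfloor j/2\rfloor})$ such vertices, and $j\le 2k$.

By Lemma 4(b), the middle walk meets $V_0\setminus\{u\}$ with probability $O(1/n)$. The same holds at the tail, because the law of the direction sequence is invariant under reversal. Together with Lemma 4(a), this shows that the events $\{\hat\gamma\text{ regular}\}$ and $\{N=0\}$ differ by probability $O(1/n)$.

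*Step 2: coupling with $Q_n$.* Let $\gamma^0$ have law $Q_n$. In each coordinate where $y_{\mathbf e}$ and $z$ agree, the two laws $P,P'$ of the number of jumps satisfy $\sum_j(1+j)|P(j)-P'(j)|=O(1/n)$. Couple these numbers maximally, independently over coordinates. When they agree, use the same jump times, rescaled by $\tau/\theta_n$. The total number of jumps in all remaining coordinates has bounded mean.

An *insertion* adds to $\gamma$ two jumps in the same direction, at times $s<s'$ in the same gap. Call the result $\gamma^+$. For large fixed $K$, with probability $1-O(1/K)$, the walk $\hat\gamma$ and all the walks $\widehat{\gamma^+}$ are $K$-close to $\gamma^0$. Stability therefore gives
$$Q[\tilde G]\to g,\qquad \sup_{\gamma^+}|\tilde G(\gamma^+)-\tilde G(\gamma)|\to0\ \text{ in probability.}\tag{3.2}$$

*Step 3: removing reversals.* Measure insertions by counting measure on the direction times $ds\,ds'$. Their total mass is $U$. Deleting a marked reversal is inverse to an insertion, and it preserves the endpoint. So for $\Psi\ge0$,
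$$Q[N\Psi(\gamma)]=Q\Big[\int\Psi(\gamma^+)\,d\gamma^+\Big].\tag{3.3}$$
In particular $Q[N]=Q[U]=O(1)$.

An insertion raises $N$ by exactly one, unless its direction is that of an adjacent jump or its gap lies inside a reversal. Given the directions, each squared gap has mean $O(n^{-2})$. So the exceptional insertions have expected mass $O((1+Q[N])/n)=o(1)$.

Let $\psi(\zeta)=Q[\zeta^N\tilde G]$ for $\zeta\in[0,1]$. Apply (3.3) with $\Psi=\zeta^{N-1}\tilde G\,\mathbf 1_{N\ge1}$. By (2.5) and (3.2), $\psi'(\zeta)=\kappa\psi(\zeta)+o(1)$ uniformly in $\zeta$. Hence $\psi(0)=e^{-\kappa}\psi(1)+o(1)$. With Step 1, this is (3.1). ∎

**Lemma 6.** *Let $z=\mathbf 1$. Let $\mathcal A_n$ be a set of paths that is invariant under coordinate permutations, with $S_n(\mathcal A_n)\to g$. Then $\mathbf 1_{\mathcal A_n}$ has value $g$.*

*Proof.* The normalizing constant of $S_n$ is $Z_n=Q_n(\text{self-avoiding})$. It tends to $e^{-\kappa}$, by Lemma 5 with $k=0$.

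Let $a_l$ count the regular paths in $\mathcal A_n$ of length $l$ with a given generic end pair. By symmetry, $a_l$ does not depend on that pair. Let $I=\{l:|l-\sqrt2\,\mathsf En|\le n^{2/3}\}$. By Chebyshev's inequality, the left side of (3.1) is
$$\frac1{m_\tau(y_{\mathbf e})}\sum_{l\in I}a_l\frac{\tau^{l-2k}}{(l-2k)!}+o(1).$$
Write $\tau=\mathsf E+\xi/n$. Uniformly for $l\in I$,
$$m_\tau(y_{\mathbf e})\sim2^ke^{\sqrt2\xi},\qquad \frac{\tau^{l-2k}}{(l-2k)!}\sim2^kn^{2k}e^{\sqrt2\xi}\,\frac{\mathsf E^l}{l!}.$$
There are $(1+o(1))n^{2k}$ generic end pairs. So the left side of (3.1) equals $Z_nS_n(\mathcal A_n\cap\mathcal R_n)+o(1)$, where $\mathcal R_n$ is the set of regular paths with generic ends and length in $I$.

Taking $\mathcal A_n$ to be all paths and comparing with Lemma 5 shows that $S_n(\mathcal R_n)\to1$. The claim follows. ∎

Give direction $i$ the factor $\coth\theta$ if $z_i=1$, and $\tanh\theta$ otherwise. For a head or tail $\omega$, let $\chi(\omega)$ be the product of the factors of its directions. Define
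$$W_{n,k}=\sum_{\text{heads }\omega}\chi(\omega)e^{-\lambda nX(\omega)},$$
and define $W'_{n,k}$ in the same way from tails. These two variables are independent.

**Proposition 7.** *For fixed $k$, we have $\mathbb EW_{n,k}\to1$, and $W_{n,k}\to W_k$ in law. The same holds for $W'_{n,k}$. If $G_n$ has value $g$, then for every $\xi$,*
$$\mathbb E\Big[\sum_{\pi\text{ regular}}G_n(\pi)\mathbf 1\{X(\pi)\le\theta_n+\xi/n\}\,\Big|\,\mathcal F_k\Big]-c_*g\,e^{\lambda\xi}\,W_{n,k}W'_{n,k}\to0\quad\text{in }L^1.$$

*Proof.* An edge weight $w$ satisfies $n\mathbb Ee^{-\lambda nw}\to1/\lambda$, and the direction factors have average tending to $\lambda$. This gives the mean.

Keep only the edges of weight at most $M/n$, and explore $k$ generations from $\mathbf 0$. The number of edges found is tight. With probability tending to one, no direction occurs twice among them, and then they form a tree. The binomial offspring counts and rescaled weights converge to those of the marked Poisson tree truncated at $M$. The discarded terms have total mean at most $Ce^{-\lambda M}$, both in $W_{n,k}$ and in $W_k$. Letting $M\to\infty$ proves convergence in law.

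The conditional expectation equals
$$\sum_{\mathbf e}m_{\tau_{\mathbf e}}(y_{\mathbf e})\,Q_{y_{\mathbf e},\tau_{\mathbf e}}\big[\mathsf p(\gamma)\mathbf 1\{\hat\gamma\text{ regular}\}G_n(\hat\gamma)\big],\qquad \tau_{\mathbf e}=\theta_n+\xi/n-X(\mathbf e),$$
where terms with $\tau_{\mathbf e}\le0$ vanish. Expand $W_{n,k}W'_{n,k}$ over end pairs as well. By (2.1), (2.2) and (2.6), the terms of both sums are at most $Ce^{-cnX(\mathbf e)}$. Since $p$ is bounded, the non-generic pairs contribute $O(1/n)$ in mean. The pairs with $nX(\mathbf e)>M$ contribute $O(e^{-cM/2})$ in mean.

For each remaining pair $\mathbf e=(\omega,\omega')$, equations (2.2), (2.6) and (3.1) show that the corresponding term is, uniformly,
$$(c_*g+o(1))\,e^{\lambda\xi}\chi(\omega)\chi(\omega')e^{-\lambda nX(\mathbf e)}.$$
Let $n\to\infty$ and then $M\to\infty$. ∎

## 4. Near-optimal paths do not share middle edges

Fix $b\in\mathbb R$ and put $\tau=\theta_n+b/n$. Call a path from $\mathbf 0$ to $z$ *light* if its weight is at most $\tau$. For regular $\pi$, let $\mathcal B_\pi$ be the event that some other light regular path shares a middle edge with $\pi$. Put
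$$\Delta_{n,k}=\sum_{\pi\text{ regular}}\mathbb P(\pi\text{ is light},\ \mathcal B_\pi).$$

**Proposition 8.** $\lim_{k\to\infty}\limsup_{n\to\infty}\Delta_{n,k}=0$.

*Proof.* Let $\pi$ be light and regular, with vertices $\pi_0,\dots,\pi_l$ and times $s_0,\dots,s_l$. A *bypass* is a path that joins two distinct vertices of $\pi$ and uses no edge of $\pi$.

*Claim.* Suppose that $\mathcal B_\pi$ holds and $\tau-s_l\le A/n$. Then there are $i<j$, with $i>k$ or $j<l-k$, and a bypass between $\pi_i$ and $\pi_j$ of weight at most $s_j-s_i+A/n$.

To prove this, let $\pi'$ witness $\mathcal B_\pi$, and cut $\pi'$ at every visit to a vertex of $\pi$. Each segment is an edge of $\pi$ or a bypass. At least one is a bypass, since $\pi'\ne\pi$.

Define the *excess* of a segment running from $\pi_i$ to $\pi_j$ as its weight minus $(s_j-s_i)$, whichever of $i,j$ is larger. The excesses sum to $X(\pi')-s_l\le A/n$. An edge of $\pi$ has nonnegative excess in either direction. So some bypass has excess at most $A/n$, and hence weight at most $|s_j-s_i|+A/n$.

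Suppose that this bypass had one endpoint in $V_0$ and the other in $V_z$. As $\pi'$ is regular, the bypass would contain every middle edge of $\pi'$. One of these is an edge of $\pi$, which is a contradiction. The claim follows.

Now let $Q=Q_{z,\tau}$, and condition on the weights along $\pi$:
$$\Delta_{n,k}=m_\tau(z)\,Q\Big[\mathsf p(\gamma)\mathbf 1\{\gamma\text{ regular}\}\,\mathbb P(\mathcal B_\pi\mid\pi\text{ has the weights of }\gamma)\Big].$$
Here $\pi$ is the path traced by $\gamma$, and $m_\tau(z)\mathsf p(\gamma)\le C$. We discard two events.

* The event $\tau-s_l>A/n$. By (2.1), its probability is $m_{\tau-A/n}(z)/m_\tau(z)\le e^{-c_0A}$.
* The event that $[0,R/n]$ or $[\tau-R/n,\tau]$ contains at least $k$ jumps. By Markov's inequality, its probability is at most $CR/k$.

Outside these events, the piece $\sigma$ between the vertices given by the claim satisfies $h=s_i+(\tau-s_j)\ge R/n$.

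The edges of a bypass are unaffected by the conditioning. By (2.6), a given bypass of length $a'$ has weight at most $t+A/n$ with probability at most $C(t+A/n)^{a'}/a'!$. The total length $a+a'$ is even. It is not two, since the bypass uses no edge of $\pi$. So $\sigma$ has such a bypass with conditional probability at most $C\min(1,\Phi_A(\sigma))$.

Lemma 3 now gives
$$\Delta_{n,k}\le C\big(e^{-c_0A}+R/k\big)+C_A\big(1/n+e^{-cR}\big),$$
with constants independent of $k$ and $R$. Let $n$, $k$, $R$ and $A$ tend to infinity, in that order. ∎

## 5. Proofs of Theorems A and B and of the Corollary

Let $\Xi$ be the point process of light regular paths, regarded as timed walks. Let $\Lambda=\mathbb E[\Xi\mid\mathcal F_k]$. The next lemma is a variant of the Chen–Stein bounds in [AGG].

**Lemma 9.** *For fixed $k$, the total variation distance between the law of $\Xi$ and that of the Cox process directed by $\Lambda$ is at most $4\Delta_{n,k}+o(1)$.*

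*Proof.* Work conditionally on $\mathcal F_k$. For regular $\pi$, let $\gamma_\pi$ be its timed walk, let $I_\pi$ indicate that it is light, and let $p_\pi=\mathbb EI_\pi$. Let $\Xi^\pi$ consist of the points of $\Xi$ that share no middle edge with $\pi$. Then $\Xi^\pi$ is independent of $\gamma_\pi$.

Let $\Psi$ be a measurable $[0,1]$-valued function of point configurations. For a configuration $\eta$ and $\zeta\in[0,1]$, form $\eta^\zeta$ by keeping each point with probability $\zeta$ and adding an independent Poisson process of intensity $(1-\zeta)\Lambda$. Put
$$D_\zeta(\eta,\gamma)=\mathbb E[\Psi(\eta^\zeta+\delta_\gamma)-\Psi(\eta^\zeta)]\in[-1,1].$$
Differentiating the binomial and Poisson probabilities gives
$$\frac d{d\zeta}\mathbb E\Psi(\Xi^\zeta)=\sum_\pi\Big(\mathbb E[I_\pi D_\zeta(\Xi-\delta_{\gamma_\pi},\gamma_\pi)]-\mathbb E[\tilde I_\pi D_\zeta(\Xi,\tilde\gamma_\pi)]\Big),$$
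where $(\tilde I_\pi,\tilde\gamma_\pi)$ is a copy of $(I_\pi,\gamma_\pi)$ independent of $\Xi$.

If the first argument of $D_\zeta$ is replaced by $\Xi^\pi$ in both expectations, they become equal. The two replacements cost at most $2\mathbb P(I_\pi=1,\mathcal B_\pi)$ and $2p_\pi(\mathbb P(\mathcal B_\pi)+p_\pi)$, respectively.

The events $\{I_\pi=1\}$ and $\mathcal B_\pi$ are both decreasing in the weights. Harris' inequality therefore gives $p_\pi\mathbb P(\mathcal B_\pi)\le\mathbb P(I_\pi=1,\mathcal B_\pi)$.

Integrate over $\zeta$ and average over $\mathcal F_k$. The distance is at most $4\Delta_{n,k}+2\mathbb E\sum_\pi p_\pi^2$. The last term vanishes, since $p_\pi\le C/(|z|-2k)!$ and $\mathbb E\sum_\pi p_\pi\le C$. ∎

**Proof of Theorem A.** Apply Proposition 7 with $G_n=1$. The mean number of light regular paths tends to $c_*e^{\lambda b}$ for every $k$, including $k=0$. So for fixed $k$, with probability tending to one, every light path is regular.

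Let $\Lambda^*$ be the image of $\Lambda$ under $\gamma\mapsto(n(s_l-\theta_n),Y_n(\gamma))$. For Lipschitz $\varphi:\mathbb R^q\to[0,1]$, Lemma 5 shows that
$$\varphi(Y_n)\text{ has value }\textstyle\int\varphi\,d\mu.\tag{5.1}$$
Proposition 7 then evaluates $\Lambda^*$, jointly, on the test functions $\mathbf 1_{(-\infty,\xi]}\otimes\varphi$ with $\xi\le b$. Countably many of these determine weak convergence of finite measures. Hence $\Lambda^*$ converges in law to
$$c_*W_kW_k'\,\lambda e^{\lambda\xi}d\xi\otimes\mu\quad\text{on }(-\infty,b]\times\mathbb R^q.$$
The corresponding Cox processes converge as well, as their Laplace functionals show. Now let $k\to\infty$, using Lemma 9, Proposition 8 and $W_k\to W$. This proves the convergence of the point process.

Since $WW'>0$, the limit has a point below level $b$ with probability tending to one as $b\to\infty$. Its lowest point is almost surely unique, and carries an independent mark of law $\mu$. The continuous mapping theorem gives the remaining assertions. ∎

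**Proof of Theorem B.** The set $\mathcal A_n=\{\pi:\mathbb P(\Gamma_n=\pi)>S_n(\pi)\}$ is invariant under coordinate permutations. Pass to any subsequence along which $S_n(\mathcal A_n)$ converges, say to $g$.

By Lemmas 5 and 6, $Y_n=\mathbf 1_{\mathcal A_n}$ satisfies (5.1), with $\mu$ the Bernoulli law of mean $g$. The proof of Theorem A used stability only through (5.1). So $\mathbb P(\Gamma_n\in\mathcal A_n)\to g$ along the subsequence. Hence $\mathbb P(\Gamma_n\in\mathcal A_n)-S_n(\mathcal A_n)\to0$, and this difference is half the sum in the theorem. ∎

**Proof of the Corollary.** (1) The statistic $(l-\lambda_n\theta_nn)/\sqrt n$ is stable. Under $Q_n$, the length $l$ is a sum of independent parity-conditioned Poisson variables, with $Q_n[e^{ul}]=m_{\theta_ne^u}(z)$. Differentiating the logarithm twice gives the stated variance. Apply Lyapunov's central limit theorem and Theorem A.

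(2) If $\gamma'$ is $K$-close to $\gamma$, then $|\gamma(s)+\gamma'(s)|$ is at most $2K$ plus the number of jumps of $\gamma$ within $K/n$ of $s$. This bound has bounded mean, so the statistic is stable. Under $Q_n$, the distance $|\gamma(s)+\gamma(s+t)|$ is binomial with parameters $n$ and $D$, by (2.3) and (2.4). Apply Theorem A.

(3) The limit law in Theorem A is that of $(\log\mathcal E-\log c_*-\log W-\log W')/\sqrt2$, where $\mathcal E$ is an independent standard exponential. Martinsson's $L^q$ bounds give convergence of all moments, and $\operatorname{Var}\log\mathcal E=\pi^2/6$. ∎

## 6. Proof of Theorem C

As in [FP, BK], the extra time comes from delays at the endpoints. Here we balance these delays against the distance. We use (1.1), which is uniform in the target because it holds for every sequence.

### Upper bound

Fix $\varepsilon>0$, and then a sufficiently small $\eta>0$. Put $r=\lfloor\eta n\rfloor$ and $q=1-e^{-\varepsilon}$. Let $\sigma_u$ be the $3r$th smallest edge weight at $u$. It is a sum of independent exponentials of rates $n-j$, $0\le j<3r$. Hence $\mathbb Ee^{(1-4\eta)n\sigma_u}\le\eta^{-3\eta n}$.

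For small $\eta$, all $s\in[0,2\log2]$ and $|u+v|\ge2$, it follows that
$$\mathbb P(\sigma_u>s+\varepsilon)\le\mathbb P(\sigma_u+\sigma_v>s+\varepsilon)\le e^{-n(s+\varepsilon/2)}.$$
Since $\binom nd\le e^{nH(d/n)}$, a union bound shows that with high probability
$$\sigma_v\le H\big(\tfrac{|v|}n\big)+\varepsilon\ \text{ for all }v,\qquad \sigma_u+\sigma_v\le\log2+H\big(\tfrac{|u+v|}n\big)+\varepsilon\ \text{ whenever }|u+v|\ge2.\tag{6.1}$$
We show that, with high probability, all pairs satisfy
$$T(u,v)\le\sigma_u+\sigma_v+\vartheta(|u+v|/n)+15\varepsilon.\tag{6.2}$$
Together, (6.1) and (6.2) give both upper bounds. For adjacent pairs, use the first part of (6.1) and $\theta^*\ge\log2$.

*Case 1: $3\le d=|u+v|\le n-2r$.* Choose disjoint sets $J_1,J_2$ of $r$ coordinates each, on which $u$ and $v$ agree. Let $J=J_1\cup J_2$. Expose the edges at $u$ and $v$ in directions outside $J$. The $r$ lightest at each vertex lead to $2r$ distinct vertices $u_1,\dots,u_r$ and $v_1,\dots,v_r$, at costs at most $\sigma_u$ and $\sigma_v$ respectively.

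Call $i\in J_1$ *good* if, for some index $a=a(i)$, the edges in direction $i$ at $u_a$ and $v_a$ both have weight at most $\varepsilon$. Each $i$ independently fails to be good with probability $(1-q^2)^r$. So at least $r/2$ indices are good, except with probability $e^{-cn^2}$.

For each good $i$ and each $j\in J_2$, consider the event that both of the following hold, where $a=a(i)$ and $e_i$ is the $i$th unit vector.

* The edges in direction $j$ at $u_a+e_i$ and $v_a+e_i$ have weight at most $\varepsilon$.
* The vertices $u_a+e_i+e_j$ and $v_a+e_i+e_j$ are joined, within the subcube obtained by freezing the coordinates in $J$, at cost at most $\vartheta(|u_a+v_a|/(n-2r))+\varepsilon$.

These events involve disjoint sets of unexposed edges. By (1.1), each has probability at least $q^2/2$. So one of them occurs, except with probability $e^{-cn^2}$. For small $\eta$, uniform continuity of $\vartheta$ then gives (6.2) with $6\varepsilon$ in place of $15\varepsilon$. A union bound covers all pairs in this case.

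*Case 2: $d\le2$ or $d>n-2r$.* There are at least $\binom{n-2r}{2r}$ vertices $w$ with $|w+v|=2r$ and $3\le|u+w|\le n-2r$. They are pairwise non-adjacent, so their variables $\sigma_w$ are independent. With high probability, every such pair $(u,v)$ therefore has such a $w$ with $\sigma_w\le\varepsilon$.

Apply Case 1 to $(u,w)$ and $(w,v)$. For small $\eta$ we have $\vartheta(|u+w|/n)+\vartheta(2r/n)\le\vartheta(d/n)+\varepsilon$, and (6.2) follows.

### Lower bound

Fix $\alpha\in(0,1)$, a small $\varepsilon>0$, and even integers $d$ with $d/n\to\alpha$. Let $\zeta_v$ be the least edge weight at $v$. On vertices with $|v|$ even, these are independent exponentials of rate $n$. Call an ordered pair $(u,v)$ of such vertices at distance $d$ *slow* if $\zeta_u>\log2-\varepsilon$ and $\zeta_v>H(\alpha)-\varepsilon$.

The number of $u$ satisfying the first condition is binomial with mean $e^{\varepsilon n+o(n)}$. For each $u$, so is the number of $v$ at distance $d$ satisfying the second. By Chernoff's bound and a union bound, with high probability all these counts are at least half their means. The number of slow pairs is then at least a quarter of its mean.

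Call $(u,v)$ *linked* if some neighbor of $u$ is joined to some neighbor of $v$ by a path that avoids $u$ and $v$ and has weight at most $\vartheta(\alpha)-\varepsilon$. This event is independent of $(\zeta_u,\zeta_v)$. Its probability is at most
$$n^2\max_{||x|-d|\le2}m_{\vartheta(\alpha)-\varepsilon}(x)=o(1).$$
By Markov's inequality, with high probability some slow pair is not linked. For that pair,
$$T(u,v)\ge\log2+H(\alpha)+\vartheta(\alpha)-3\varepsilon.$$

The same argument, with $u=\mathbf 0$ and no condition on $\zeta_u$, gives $\max_vT(\mathbf 0,v)\ge H(\alpha)+\vartheta(\alpha)-2\varepsilon$ with high probability. Let $\varepsilon\to0$ and optimize over $\alpha$. ∎
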